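# Rational solutions of the Laguerre–Freud equations and the discrete–continuous bispectral problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that three classes of three-term recurrences coincide. The first consists of the Laguerre–Hahn recurrences with coefficients rational in $n$. The second consists of the recurrences having a solution that is an eigenfunction of a differential operator, of any order, in the spectral variable. The third consists of the rational Darboux transforms of three explicit hypergeometric families. This determines the rational solutions of the Laguerre–Freud equations for all semiclassical weights at once. It also gives the discrete analogue of the Duistermaat–Grünbaum theorem, and shows that the list conjectured by Grünbaum and Yakimov is incomplete.

## 1. Introduction

Monic orthogonal polynomials satisfy $Jy=xy$, where
$$J=T+b(n)+a(n)T^{-1},\qquad (Ty)_n=y_{n+1},\qquad a(n)\neq0 .$$
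The classical polynomials have two further properties: $a$ and $b$ are rational in $n$, and the polynomials are eigenfunctions of a fixed differential operator.

Clarkson and Jordaan [CJ] study the semiclassical weight $x^\lambda e^{-x^3/3+tx}$. For such weights one has instead a ladder relation, whose compatibility conditions are nonlinear difference equations for $a$ and $b$. These are the Laguerre–Freud equations, which include discrete Painlevé equations and their higher-order analogues. We answer two questions.

* When do the Laguerre–Freud equations have a solution rational in $n$?
* Which operators $J$ have an eigenfunction that is also an eigenfunction of a differential operator in $x$?

### Previous results

The second question is the discrete–continuous bispectral problem. Duistermaat and Grünbaum [DG] solved its analogue for Schrödinger operators. For $J$, Grünbaum and Haine [GH] settled differential order two, extending Bochner's theorem [B]. Families of higher order were constructed in [GHH, HI, GY], and Grünbaum and Yakimov [GY] conjectured that these exhaust the solutions.

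The strongest general result is that of Castillo and Shapiro [CS]. They solve the Bochner–Krall problem, which is the case where the eigenfunctions and the coefficients of the differential operator are polynomials. Castillo [C] extends this to longer recurrences, again for polynomial eigenfunctions.

For the first question, the Laguerre–Hahn families of lowest class were listed by Bouakkaz and Maroni [BM]. I know of no earlier classification without a bound on the class.

### Definitions

Coefficients are complex. Sequences are considered for large $n$, and a sequence is *rational* if it agrees with a rational function for all large $n$.

The operator $J$ is **bispectral** if $J\psi=x\psi$ has a nonzero solution $\psi_n(x)$, meromorphic on some domain, with $L\psi_n=\lambda(n)\psi_n$. Here $L$ is a differential operator with meromorphic coefficients independent of $n$, and $\lambda$ is not eventually constant.

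The Stieltjes series $S_n\in x^{-1}\mathbb C[[x^{-1}]]$ are defined by
$$S_n=1/\big(x-b(n)-a(n+1)S_{n+1}\big).$$
The operator $J$ is **Laguerre–Hahn** if one, and hence every, $S_n$ satisfies a Riccati equation over $\mathbb C(x)$ [Ma]. A moment functional is **semiclassical** if its series $S_0$ satisfies a first-order linear equation over $\mathbb C(x)$. This is equivalent to a Pearson equation.

A **rational Darboux step** at $x_0\in\mathbb C$ is the passage from $J$ to $\tilde J$, where
$$J-x_0=(1-\ell T^{-1})(T-\rho),\qquad \tilde J-x_0=(T-\rho)(1-\ell T^{-1}),\qquad \rho,\ell\in\mathbb C(n).$$

A **Bochner operator** is one of the following, up to an affine change of $x$ and a complex translation of $n$. We attach a polynomial $\sigma$ to each family.

| Family | $b(n)$ | $a(n)$ | $\sigma(x)$ |
|---|---|---|---|
| (H) | $0$ | $n$ | $1$ |
| (L) | $2n+1$ | $n^2-\kappa$ | $x$ |
| (J) | $-\dfrac{\nu}{n(n+1)}$ | $\dfrac{\delta n^4-\kappa n^2+\nu^2}{n^2(4n^2-1)}$ | $x^2-\delta$ |

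Here $\kappa,\nu\in\mathbb C$, $\delta\in\{0,1\}$ and $a\not\equiv0$. These are the associated Hermite, Laguerre, Jacobi ($\delta=1$) and Bessel ($\delta=0$) recurrences, including the degenerate case $\delta=\kappa=0$.

### Results

**Theorem 1.** *The following are equivalent.*

1. *$J$ is bispectral.*
2. *The sequences $a,b$ are rational, and some nonzero meromorphic solution of $J\psi=x\psi$ satisfies a nontrivial homogeneous linear differential equation in $x$, with coefficients polynomial in $n$ and meromorphic in $x$.*
3. *The sequences $a,b$ are rational, and $J$ is Laguerre–Hahn.*
4. *$J$ is obtained from a Bochner operator by finitely many rational Darboux steps.*

**Theorem 2.** *Let a quasi-definite semiclassical functional have monic orthogonal polynomials $P_n$. Assume that $S_0$ lies in no field $\mathbb C(x,\sqrt{\sigma})$ with $\sigma$ a quadratic polynomial. Then $a,b$ are rational if and only if the $P_n$, for large $n$, are eigenfunctions of one nonscalar differential operator with polynomial coefficients.*

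The excluded case is that of rational modifications of the Chebyshev weight.

For positive measures, the last property in Theorem 2 is classified in [CS]. Up to an affine change and a constant factor, it holds exactly for
$$e^{-x^2}dx,\qquad x^\alpha e^{-x}dx+M\delta_0,\qquad (1-x)^\alpha(1+x)^\beta dx+M\delta_1+N\delta_{-1},$$
where a mass is allowed only at an endpoint whose exponent is a nonnegative integer. Outside the excluded case, **these are therefore the only positive semiclassical measures with rational recurrence coefficients.** This list is the only result we import from [CS]. Both theorems are proved in full below.

**An operator missing from the conjectured list.** Take (J) with $\delta=\kappa=0$ and $\nu=1$. Put $x=-8/\zeta^2$. Up to factors depending on $n$, the Bessel functions $\mathcal C_{2n+1}(\zeta)$ solve the recurrence. With $\varphi(n)=n^2+n+c$, there is a step at $0$ given by
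$$\rho=\frac{\varphi(n+1)}{(n+1)(2n+1)\varphi(n)},\qquad \ell=\frac{\varphi(n-1)}{n(2n+1)\varphi(n)},$$
and it produces
$$\tilde a=\frac{\varphi(n+1)\varphi(n-1)}{n(n+1)(2n+1)^2\varphi(n)^2}.$$
Put $m=2n+2$, $\vartheta=\zeta\partial_\zeta$ and $H=\vartheta^2+\zeta^2+4c$. Up to normalisation, the new eigenfunctions are $\psi_n=(H+2\vartheta)\mathcal C_m$. The identity $(H-2\vartheta)(H+2\vartheta)=H^2-4(\vartheta^2+\zeta^2)$ gives
$$(H+2\vartheta)(H-2\vartheta)\psi_n=\big((m^2+4c)^2-4m^2\big)\psi_n .$$
For generic $c$ and a generic translation of $n$, this is a bispectral operator on all of $\mathbb Z$, with $\tilde a$ nowhere zero. It is not a Bochner operator, because $\tilde a$ has five distinct poles. It is not a rational Darboux transform of a Laguerre or Jacobi operator, because $\tilde a\sim\frac14n^{-4}$. So it lies outside the list conjectured in [GY].

**Scope.** For a doubly infinite operator, Theorem 1 applies at each end. If the $\psi_n$, $n\in\mathbb Z$, are linearly independent, the proof of Lemma 5.2 gives the same rational formulas for all but finitely many $n\in\mathbb Z$. Coefficients that are rational only on residue classes are not classified here.

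**Method.** We use Darboux steps to minimise the poles of a ladder relation. Any singularity that survives and is not hypergeometric produces a formal matrix series commuting with the recurrence. The main point is that such a series yields a *rational* commuting matrix. The recurrence is then Darboux equivalent to one with constant coefficients.

## 2. Ladders and Darboux steps

Put $k=\mathbb C(n)$, $f^\pm(n)=f(n\pm1)$ and $\Delta f=f^+-f$. A prime denotes $\partial_x$. We write $\deg$ for the degree in $n$ of a rational function, and $\deg_x$ for its degree in $x$. In §§2–4 we assume $a,b\in k$.

With $Y=(y_n,y_{n-1})^{\mathsf T}$, the recurrence reads
$$Y^+=BY,\qquad B=\begin{pmatrix}x-b&-a\\1&0\end{pmatrix}\in GL_2(k[x]).$$
We study nonzero $A\in\mathfrak{sl}_2(k(x))$ satisfying
$$A^+B-BA=\varepsilon B',\qquad \varepsilon\in\{0,1\}.\tag{2.1}$$
A solution with $\varepsilon=1$ is a **ladder**. It makes the *Lax pair* $Y'=AY$, $Y^+=BY$ compatible. If there is a solution with $\varepsilon=0$, we say that $J$ has **Chebyshev type**. Otherwise a ladder, if one exists, is unique.

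Comparing entries shows that (2.1) is equivalent to
$$A=\begin{pmatrix}u&a\theta\\-\theta^-&-u\end{pmatrix},\qquad
\begin{aligned}u^++u&=-(x-b)\theta,\\ (x-b)\Delta u+a^+\theta^+-a\theta^-&=\varepsilon.\end{aligned}\tag{2.2}$$
For $\varepsilon=1$ these are the compatibility conditions used in [CJ]. They imply
$$\Delta Q=-\varepsilon\theta,\qquad Q:=-\det A=u^2-a\theta\theta^-.\tag{2.3}$$

The monic common denominator of $A$ in $k[x]$ is shift invariant, so it lies in $\mathbb C[x]$. At a finite point, $A$ and $\theta$ have the same pole order.

At $x=\infty$ we have $u\sim p(n)x^{j+1}$ and $\theta\sim-(p+p^+)x^j$, where $j=\deg_x\theta$. For a ladder, (2.2) gives
$$j=-2\ \text{ and }\ \Delta p=1,\qquad\text{or}\qquad j\ge-1\ \text{ and }\ p\in\mathbb C^\times.\tag{2.4}$$

A line spanned by $v$ is *invariant* if $Bv$ is proportional to $v^+$. The invariant lines are those spanned by $(\rho^-,1)^{\mathsf T}$, where
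$$\rho+a/\rho^-=x-b.\tag{2.5}$$

**Lemma 2.1.** *Let $\mathcal M\supset\mathbb C(x)$ be a field on which the shift acts trivially.*

*(a) If (2.1) has a nonzero traceless solution over $\mathcal M(n)$, it has one over $k(x)$.*

*(b) Equation (2.5) has no solution in $k(x)$. If it has one in $\mathcal M(n)$, then $J$ has Chebyshev type.*

*Proof.* We may assume that $\mathcal M$ is algebraically closed.

(a) The poles in $n$ of the solution that lie outside $\mathbb C$ form a finite shift-invariant set, so there are none. The entries therefore lie in $k\otimes_{\mathbb C}\mathcal M$. Apply a $\mathbb C(x)$-linear functional $\mathcal M\to\mathbb C(x)$. Choose it to fix $1$ if $\varepsilon=1$, and to give a nonzero result if $\varepsilon=0$.

(b) If $\rho\in k(x)$, then $\rho$ and $1/\rho^-$ have the same denominator in $k[x]$. Hence $\deg_x\rho=0$, which contradicts (2.5) at $x=\infty$.

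A solution in $\mathcal M(n)$ is therefore moved by some automorphism of $\mathcal M$ over $\mathbb C(x)$. This gives two invariant lines. The matrix acting on them by $+1$ and $-1$ solves (2.1) with $\varepsilon=0$. Now apply (a). ∎

Darboux steps at $x_0$ correspond to solutions $\rho\in k$ of (2.5) at $x=x_0$, with $\ell=a/\rho^-$. They give
$$\tilde a=a\rho/\rho^-,\qquad \tilde b=b-\Delta\ell.$$
The factorisation $\tilde J-x_0=(1-\rho T^{-1})(T-\ell^+)$ reverses the step, up to $n\mapsto n+1$. Operators related by steps and shifts will be called *Darboux equivalent*. If $a,b$ are bounded, then so are $\rho,\ell$, and a step preserves the limits of $a$ and $b$.

Put $t=x-x_0$. The map $y\mapsto(T-\rho)y$ acts on $Y$ by
$$G=\begin{pmatrix}1&\ell\\0&1\end{pmatrix}\begin{pmatrix}t&0\\0&1\end{pmatrix}C,\qquad C=\begin{pmatrix}1&0\\1&-\rho^-\end{pmatrix}.$$
It carries a solution of (2.1) to the solution $\tilde A=GAG^{-1}+\varepsilon\big(G'G^{-1}-\frac1{2t}\big)$ for $\tilde J$. So having a ladder and having Chebyshev type are Darboux invariant properties.

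Part (c) of the next lemma is Moser's reduction [Mo], realised by a Darboux step.

**Lemma 2.2.** *Let $A=t^{-m}(A_0+O(t))$ solve (2.1), with $A_0\ne0$ and $m\ge\varepsilon$. The eigenvalues $\pm\mu$ of $A_0$ are constants, and its eigenlines are invariant for $B(x_0)$. The step along the $\mu$-eigenline has the following properties.*

*(a) It increases neither the pole order at any finite point nor $\deg_x\theta$.*

*(b) If $m=\varepsilon=1$, the new residue has eigenvalues $\pm(\mu+\frac12)$.*

*(c) If $Q=O(t^{2-2m})$, and either $\varepsilon=0$ or $m\ge2$, then $\tilde A=O(t^{1-m})$.*

*Proof.* The first assertions follow from $A_0^+B(x_0)=B(x_0)A_0$. Write $CAC^{-1}=\begin{pmatrix}p&q\\r&-p\end{pmatrix}$. Then
$$p=\mu t^{-m}+O(t^{1-m}),\qquad q=-a\theta/\rho^-,\qquad r=O(t^{1-m}).$$
The matrix $\tilde A$ is conjugate over $k$ to
$$\begin{pmatrix}p+\varepsilon/(2t)&tq\\ r/t&-p-\varepsilon/(2t)\end{pmatrix}.$$
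This gives (a) and (b). In (c) we have $\mu=0$, so $t^mq$ does not vanish at $t=0$. Then $Q=p^2+qr$ gives $r=O(t^{2-m})$. ∎

## 3. Leading forms and formal solutions

### Weights

Give $n$ weight $1$, and give $t=x-x_0$ a real weight $s\ne0$. Expand functions in ascending powers of $t$ if $s<0$, and in descending powers if $s>0$. Then expand each coefficient at $n=\infty$. Half-integer powers of $t$ are allowed.

Call such a series *convergent* if only finitely many of its terms exceed any given weight. Elements of $k\otimes\mathbb C(x)$ are convergent. For a convergent series $f\ne0$, let $|f|$ be the largest weight of a term, and let $\bar f$ be the sum of the terms of that weight. Leading forms multiply, and both $\Delta$ and $\partial_n$ lower weight by at least one.

Put
$$R=(x-b)^2-2(a+a^+),\qquad h=\max(2|x-b|,\deg a).$$
Call the weight **admissible** if $|R|>h-2$.

**Lemma 3.1.** *For a solution of (2.1) and an admissible weight, $4\bar Q=\bar R\,\bar\theta^2$. If $\bar Q$ depends on $n$, then $\varepsilon=1$ and*
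$$|\theta|=1-|R|,\qquad |Q|=2-|R|,\qquad 2\bar R\,\partial_n\bar\theta+\bar\theta\,\partial_n\bar R=-4.\tag{3.1}$$
*This always happens unless $\bar R$ is a monomial of even degree in $n$.*

*Proof.* The first equation of (2.2) gives $|u|=|x-b|+|\theta|$ and
$$2(Q+Q^+)=R\theta^2+(\Delta u)^2-2\theta\,\Delta\big(a(\theta-\theta^-)\big).$$
The last two terms have weight at most $2|\theta|+h-2$. Hence $4\bar Q=\bar R\bar\theta^2$.

If $\bar Q$ depends on $n$, then (2.3) gives $\varepsilon=1$ and $\bar\theta=-\partial_n\bar Q$, and (3.1) follows. Otherwise $\bar Q$ is a monomial in $t$. Its factors $\bar R,\bar\theta$ are then monomials, and $\bar R$ has even degree in $n$. ∎

Put $d=\max(\deg b,\frac12\deg a)$. If $d\ne0$, the weight $|x|=d$ is admissible, and
$$\bar R=(x-b_0n^d)^2-4a_0n^{2d},\qquad (a_0,b_0)\neq(0,0).\tag{3.2}$$
Here $b_0$ is the coefficient of $n^d$ in $b$, and $a_0$ that of $n^{2d}$ in $a$. This form is not a monomial, so (3.1) applies.

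**Lemma 3.2.** *If (2.1) has a solution and $d>0$, then $\varepsilon=1$ and one of the following holds:*

* *$d=\frac12$ and $\deg_x\theta\le0$;*
* *$d=1$, $b_0^2=4a_0\neq0$ and $\deg_x\theta\le-1$.*

*Proof.* The form (3.2) is a polynomial in $n$, of some degree $D\ge1$, with constant term $x^2$. Comparing the lowest powers of $n$ in (3.1) shows that $\bar\theta$ is a polynomial in $n$, say of degree $i$. The highest power on the left is then $n^{i+D-1}$, with the nonzero factor $2i+D$. So $i=0$ and $D=1$, which gives the two cases.

By (2.4), the leading coefficient of $\theta$ at $x=\infty$ is a polynomial in $n$. Hence $d\deg_x\theta\le|\theta|=1-2d$. ∎

When $d\le0$ we normalise $x$ so that $b\to0$ and $4a\to\delta\in\{0,1\}$, and we put $\sigma=x^2-\delta$.

**Proposition 3.3.** *$J$ has Chebyshev type if and only if it is Darboux equivalent to an operator with constant coefficients.*

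*Proof.* For constant coefficients, take $A=B-\frac12\operatorname{tr}B$.

Conversely, let $A$ solve (2.1) with $\varepsilon=0$. We may take it to be polynomial in $x$. Then $Q\in\mathbb C[x]$, and $d\le0$ by Lemma 3.2. If $\theta\sim\theta_*(x)n^e$ as $n\to\infty$, then $4Q\sim\sigma\theta_*^2n^{2e}$. Hence
$$4Q=\sigma\theta_*^2.\tag{3.3}$$
At a multiple root of $Q$ we can divide $A$ by $t$, after using Lemma 2.2(c) if necessary. So we may assume that $Q$ is squarefree.

Then $Q$ is quadratic by (3.3). Since $\deg_xQ=2\deg_x\theta+2$, we have $\theta\in k$ and $u=px+q$ with $p\neq0$. The coefficients $p^2$, $2pq$ and $q^2-a\theta\theta^-$ of $Q$ are constant. It follows in turn that $p$, $q$, $\theta=-2p$, $a$ and $b=2q/\theta$ are constant. ∎

### From formal solutions to rational ones

**Lemma 3.4.** *Let $d\le0$. Let $E\ne0$ be a traceless matrix series in $t$ with $E^+B=BE$, whose coefficients lie in one ring $\mathbb C[n,1/g(n)]$. Suppose that $E$ converges for an admissible weight for which $\bar R$ is independent of $n$. Then $J$ has Chebyshev type.*

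*Proof.* The matrix $E$ has the form (2.2), with entries $u,\theta$ and $\varepsilon=0$. On $\mathbb C((1/n))$ we have $(T-1)(T+1)^{-1}=\tanh(\partial_n/2)$. Eliminating $u$ gives $\mathcal L\theta=0$, where
$$\mathcal Lf=a^+f^+-af^--(x-b)\tanh(\partial_n/2)\big((x-b)f\big).$$
For every convergent $f$, Taylor expansion gives
$$\mathcal Lf=-\tfrac12R\,\partial_nf-\tfrac14f\,\partial_nR+(\text{terms of weight}\le|f|+h-3).$$
Since $a,b$ are bounded, $\mathcal L$ lowers the degree in $n$.

Let $f$ be the part of $\theta$ made of positive powers of $n$. Then $\mathcal Lf=-\mathcal L(\theta-f)$ contains only negative powers of $n$. If $f\ne0$, however, the leading form of $\mathcal Lf$ is $-\frac12\bar R\,\partial_n\bar f$, which is nonzero and contains only nonnegative powers. Hence $f=0$, and all coefficients of $E$ have degree at most $0$.

Choose $N>0$ so that $g(n)$ and $g(n+N)$ are coprime. Put $B_N=B(n+N-1)\cdots B(n)$. The identity
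$$E(n)=B_N^{-1}E(n+N)B_N$$
bounds the pole orders at the zeros of $g$, uniformly over all coefficients of $E$.

The coefficients therefore lie in a finite-dimensional subspace of $k$. So $E$ is rational in $n$ over a field of Laurent series containing $\mathbb C(x)$. Apply Lemma 2.1(a). ∎

We construct such series by formal diagonalisation, keeping track of the dependence on $n$.

**Lemma 3.5.** *Let $\hat A=\tau^{-m}\sum_{j\ge0}A_j\tau^j$, where $A_j\in\mathfrak{sl}_2(\mathbb C[n,1/g])$ and $\deg A_j\le\gamma j$ for some $\gamma\geq0$. Suppose that $-\det A_0=\mu^2\in\mathbb C^\times$. Suppose also that $m\ge2$, or that $m=1$ and $2\mu\notin\mathbb Z$.*

*Then $dE/d\tau=[\hat A,E]$ has a solution $E=\sum_{j\ge0}E_j\tau^j$ with*
$$E_0=A_0,\qquad\det E=-\mu^2,\qquad E_j\in\mathfrak{sl}_2(\mathbb C[n,1/g]),\qquad\deg E_j\le\gamma j.$$
*Every solution in $\mathfrak{sl}_2(k((\tau)))$ is a $k$-multiple of $E$.*

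*Proof.* Decompose $\mathfrak{sl}_2=kA_0\oplus A_0^\perp$ for the trace form. Write $\tau^m\hat A=cA_0+N$ and $E=eA_0+X$, with $e(0)=1$ and $X(0)=0$. Note that $c(0)=1$ and $N(0)=0$. Impose
$$\tau^m\,dX/d\tau=c[A_0,X]+e[N,A_0],\qquad \mu^2e^2-\det X=\mu^2.$$
On $A_0^\perp$ we have $(\operatorname{ad}A_0)^2=4\mu^2$. The first equation therefore determines $X_j$ from earlier coefficients, by inverting $\operatorname{ad}A_0$ if $m\ge2$ and $\operatorname{ad}A_0-j$ if $m=1$. The second determines $e_j$. We only ever divide by nonzero constants, so the assertions about $E_j$ follow by induction.

The residual $dE/d\tau-[\hat A,E]$ is a multiple of $A_0$. It is orthogonal to $E$, because $\det E$ is constant. Hence it vanishes.

Finally, the leading coefficient of any nonzero solution $\tilde E$ must be a multiple of $A_0$. So $\tilde E\mapsto\operatorname{tr}(\tilde EE)$ is an injective $k$-linear map from the solutions to $k$. ∎

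**Remark 3.6.** If $A$ is a ladder and $E'=[A,E]$, then $B^{-1}E^+B$ solves the same equation. Suppose that Lemma 3.5 applies to $Y'=AY$, possibly after a gauge transformation and a change of variable. Uniqueness and the determinant then give $B^{-1}E^+B=\pm E$.

In each use below, the leading coefficient of $E$ in the original gauge is a constant multiple of that of $A$. This forces the plus sign. At a finite point it follows from $A_0^+B(x_0)=B(x_0)A_0$. At infinity it follows by comparing the $(1,1)$ entries.

## 4. Classification of ladders

**Lemma 4.1.** *Let $\sigma$ be $1$, $x$ or $x^2-\delta$. An operator having a ladder with $\sigma\theta\in k$ is a Bochner operator of the corresponding family. Each operator in the table has such a ladder.*

*Proof.* Put $\Theta=\sigma\theta$. Then $U=\sigma u=px+q$ with $p,q\in k$, and (2.2) is equivalent to
$$p^++p=-\Theta,\qquad q^++q=b\Theta,\qquad \Delta(U^2-a\Theta\Theta^-)=-\sigma\Theta .$$

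If $\deg_x\sigma\le1$, then $p$ and $\Theta$ are constant, and we rescale $x$ to make $\Theta=1$. For $\sigma=1$ we find that $q$ and $b$ are constant and $\Delta a=1$. For $\sigma=x$ we find that $\Delta q=1$ and $q^2-a$ is constant. These are (H) and (L).

For $\sigma=x^2-\delta$ we find $\Delta p=1$, and we translate $n$ to make $p=n$. The remaining equations say that
$$U=nx+\frac\nu n,\qquad\Theta=-(2n+1),\qquad U^2-(4n^2-1)a=n^2\sigma+2\nu x+\kappa\tag{4.1}$$
for constants $\nu,\kappa$, and that $b=-\nu/(n(n+1))$. This is (J). All these computations are reversible. ∎

For these ladders, the Lax pair gives $(\sigma y')'=(\sigma Q+p)y$. This has the form
$$L_0y=\lambda_0(n)y,\qquad L_0\in\mathbb C(x)[\partial_x],\tag{4.2}$$
with $\lambda_0=-n$ for (H) and (L), and $\lambda_0=n(n+1)$ for (J).

Constant coefficients are the case $(\delta,\kappa,\nu)=(1,\frac14,0)$. In particular, operators of Chebyshev type have ladders.

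**Theorem 4.2.** *An operator with rational coefficients has a ladder if and only if it is Darboux equivalent to a Bochner operator.*

*Proof.* Sufficiency follows from Lemma 4.1. For necessity, Proposition 3.3 lets us assume that $J$ does not have Chebyshev type.

Choose $J$ in its Darboux class so that the sum of the finite pole orders of its ladder is minimal. At a pole of order $m\ge2$, Lemma 2.2(c) gives
$$Q=c\,t^{-\omega}+\text{higher powers of }t,\qquad \omega\ge2m-1,\qquad c\in\mathbb C^\times.\tag{4.3}$$
The coefficient $c$ is constant because $\Delta Q=-\theta$ has pole order $m<\omega$.

We will show that Lemma 4.1 applies. We use repeatedly that $\theta$ has no pole at $x_0$ if $|\theta|$ stays bounded as $s\to-\infty$.

**Case $d=\frac12$.** For every $x_0$ and every $s<0$ we have $h=1$ and $\bar R=-4a_0n$. So $|\theta|=0$ by (3.1), and $\theta$ has no finite poles. Lemma 3.2 gives $\theta\in k$.

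**Case $d=1$.** After translating $x$, we have $R=-2b_0nx+R_1$, where $R_1\in k[x]$ has bounded coefficients. For $s<0$ we have $h=2$.

At $x_0\ne0$, (3.1) gives $|\theta|=0$ for all $s<0$, so there is no pole. At $x_0=0$, take $s=-\frac34$. Then $|R|=\frac14$, and (3.1) gives $|Q|=\frac74$. A multiple pole would give $|Q|\ge\frac94$ by (4.3). So the pole is at most simple, and Lemma 3.2 gives $x\theta\in k$.

**Case $d\le0$.** There are four kinds of points.

*(i) Infinity.* Suppose that $j=\deg_x\theta\ge-1$. By (2.4),
$$A=x^{j+1}\big(\operatorname{diag}(p,-p)+O(1/x)\big),\qquad p\in\mathbb C^\times.$$
In the variable $\tau=1/x$, the system has a pole of order $j+3\ge2$. Its coefficients have bounded degree in $n$, so Lemma 3.5 applies for some $\gamma$.

The resulting series converges for large $s$. Such weights are admissible, with $\bar R=x^2$. Remark 3.6 and Lemma 3.4 now give Chebyshev type, a contradiction. Hence $\deg_x\theta=-2$.

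*(ii) Points with $\sigma(x_0)\neq0$.* Suppose that $A$ has a pole of order $m$ there. Let $A_0,\theta_0$ be the leading coefficients. As $n\to\infty$, the constant $\mu^2=-\det A_0$ is asymptotic to $\frac14\sigma(x_0)\theta_0^2$. Thus $\mu\ne0$ and $\deg A_0=0$.

Every $s<0$ is admissible here, with $\bar R=\sigma(x_0)$. If $m\ge2$ or $2\mu\notin\mathbb Z$, we get Chebyshev type as in (i).

Otherwise $m=1$, and we choose the eigenvalue $\mu<0$. By Lemma 2.2(b), a succession of $-2\mu$ steps makes the residue nilpotent. We have just seen that a nonzero residue at such a point is invertible. So the pole has disappeared, contrary to minimality.

*(iii) The point $x_0=0$ when $\delta=0$.* Here $d<0$, and we use the weight $s=d$ of (3.2).

Suppose first that $d=-\frac12$, so that $\bar R=x^2-4a_0/n$. The lowest power $n^i$ in $\bar\theta$ contributes a nonzero multiple of $(2i-1)n^{i-2}$ to (3.1), so $i=2$. The highest power in $\bar\theta$ then contributes a positive power of $n$ that cannot cancel. This is impossible, so $d\le-1$.

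At a multiple pole, (4.3) and (3.1) give $-(2m-1)d\le|Q|=2-2d$. Hence $m\le2$.

*(iv) The points $x_0=\pm1$ when $\delta=1$.* Suppose that $m\ge2$. Here $h=0$ and $\deg R(n,x_0)\le-1$. If this degree were $-1$, then (3.1) would give $|\theta|=2$ for all $s<-1$, and there would be no pole. So the degree is at most $-2$. Every $s\in(-2,0)$ is therefore admissible, with $\bar R=2x_0t$.

Take $s=-\frac32$. Equation (3.1) would give $|Q|=\frac72$, whereas (4.3) gives $|Q|\ge\frac92$. Hence $\bar Q$ is independent of $n$, and so $\bar Q=ct^{-\omega}$. Now $4\bar Q=2x_0t\,\bar\theta^2$, and $\theta$ has pole order $m$. This forces
$$\omega=2m-1,\qquad\bar\theta\in\mathbb C^\times t^{-m}.$$

Let $u_0,\theta_0$ be the coefficients of $t^{-m}$, and put $\eta=u_0/\theta_0^-$. By (2.2), $|2u+x_0\theta^-|\le|\theta|-1$, so $\eta=-x_0/2+O(1/n)$. Conjugation by $\begin{pmatrix}1&\eta\\0&1\end{pmatrix}$ turns $A$ into $\begin{pmatrix}p&q\\r&-p\end{pmatrix}$, where
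$$r=-\theta^-,\qquad p=u-\eta\theta^-,\qquad q=(Q-p^2)/r.$$
Thus $p$ and $q$ are $O(t^{1-m})$, and
$$|p|\le|\theta|-1,\qquad |q|\le|\theta|-\tfrac32.$$

Put $t=\tau^2$, so that $|\tau|=-\frac34$. Apply the gauge transformation $\operatorname{diag}(1,\tau)$ and remove the trace. In the variable $\tau$, the system has matrix
$$2\tau\begin{pmatrix}p-\frac1{4t}&q/\tau\\ \tau r&-p+\frac1{4t}\end{pmatrix}=\tau^{2-2m}\sum_{j\ge0}\hat A_j\tau^j.$$
The estimates above give $\deg\hat A_j\le\frac34j$ and $-\det\hat A_0=4c$.

Since $2m-2\ge2$, Lemma 3.5 applies with $\gamma=\frac34$. Return to the original gauge. The leading term of $E$ is then $2\tau^{-1}A_0$, and $E$ converges for the admissible weight $s=-\frac74$. Remark 3.6 and Lemma 3.4 give Chebyshev type, a contradiction. So $m\le1$.

By (ii)–(iv), $\sigma\theta$ is a polynomial in $x$. By (i), it has degree zero. Lemma 4.1 completes the proof. ∎

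## 5. Producing a ladder

**Lemma 5.1.** *If $\psi$ is a nonzero meromorphic solution of $J\psi=x\psi$, then the $\psi_n$ with $n$ large are linearly independent over $\mathbb C$.*

*Proof.* Suppose that $\psi_m,\psi_{m-1}$ are independent over $\mathbb C(x)$. The coefficient of $\psi_m$ in $\psi_{m+j}$ has degree $j$, and the claim follows.

Otherwise, after division by a common function, all $\psi_n$ are polynomials. Their degrees cannot decrease forever. Once they fail to decrease, the recurrence makes them increase strictly. ∎

The next proof uses the commutator condition of [DG] and a wave operator, as in [W].

**Lemma 5.2.** *If $J$ is bispectral, then $\lambda$ is a polynomial for large $n$, and $a,b$ are rational.*

*Proof.* If a difference operator $D$ and a differential operator $L$ satisfy $D\psi=L\psi$, then $[J,D]\psi=[L,x]\psi$. Commuting with $x$ lowers the order. By Lemma 5.1, $\operatorname{ad}_J^N\lambda=0$ for some $N$.

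Construct $W=1+\sum_{j\ge1}w_jT^{-j}$ with $JW=WT$, by solving
$$\Delta w_j=-bw_{j-1}-aw_{j-2}^-,\qquad w_0=1,\quad w_{-1}=0.$$
Write $W^{-1}\lambda W=\sum_{j\ge0}l_jT^{-j}$. The commutator condition becomes $\Delta^Nl_j=0$. So each $l_j$, including $l_0=\lambda$, is a polynomial. Comparing coefficients gives
$$\big(\lambda(n)-\lambda(n-j)\big)w_j(n)=\sum_{i=0}^{j-1}w_i(n)\,l_{j-i}(n-i).$$
Since $\lambda$ is nonconstant, $w_1$ and $w_2$ are rational. Hence so are $b$ and $a$. ∎

The idea that differential dependence forces a Lax pair comes from parametrised difference Galois theory [HS]. Here there is a direct proof.

**Lemma 5.3.** *Condition (2) of Theorem 1 implies that $J$ has a ladder.*

*Proof.* Let $\mathcal M$ be the field of meromorphic functions on the domain, and put $Y=(\psi,\psi^-)^{\mathsf T}$. Let $V_j$ be the $\mathcal M(n)$-span of the entries of $Y,\dots,Y^{(j)}$, with $V_{-1}=0$. These spaces are stable under the shift, because
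$$(Y^+)^{(j)}=BY^{(j)}+jB'Y^{(j-1)}.$$
By hypothesis there is a least $N$ with $\dim V_N/V_{N-1}<2$.

If this dimension is $1$, the image of $Y^{(N)}$ defines an invariant line over $\mathcal M(n)$. By Lemma 2.1(b), $J$ has Chebyshev type, and so it has a ladder.

If the dimension is $0$, then $N\geq1$ and $Y^{(N)}=\sum_{j<N}C_jY^{(j)}$ for unique matrices $C_j$. Shift this identity and compare the coefficients of $Y^{(N-1)}$. The result is
$$C_{N-1}^+B=BC_{N-1}+NB'.$$
As $\det B$ is independent of $x$, the trace of $C_{N-1}$ is shift invariant. So the traceless part of $C_{N-1}/N$ solves (2.1) with $\varepsilon=1$. Apply Lemma 2.1(a). ∎

For rational $a,b$, the $S_n$ with $n$ large are the values of a single series $S\in k[[1/x]]$.

**Lemma 5.4.** *Let $a,b\in k$.*

*(a) Every solution of (2.1) gives $\varepsilon S'=a\theta^-S^2+2uS+\theta$.*

*(b) If $J$ is Laguerre–Hahn, it has a ladder.*

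*(c) If some $S_n$ has degree at most $2$ over $\mathbb C(x)$, then $J$ has Chebyshev type.*

*Proof.* Substituting $1/S=x-b-a^+S^+$ gives the identity
$$\phi S'-vS^2-2uS-\theta=a^+S^2\big(\phi (S^+)'-v_1(S^+)^2-2u_1S^+-\theta_1\big),$$
where
$$v_1=a^+\theta,\qquad u_1=-u-(x-b)\theta,\qquad a^+\theta_1=\phi+v+2(x-b)u+(x-b)^2\theta.\tag{5.1}$$
For $\phi=\varepsilon$, the condition $(v_1,u_1,\theta_1)=(v,u,\theta)^+$ is equivalent to (2.2) together with $v=a\theta^-$.

(a) The difference $Z$ of the two sides satisfies $Z=a^+S^2Z^+$. Comparing orders at $x=\infty$ gives $Z=0$.

(b), (c) Start from a nontrivial relation $\phi S_n'=vS_n^2+2uS_n+\theta$ over $\mathbb C[x]$, with $\phi=0$ in case (c). Choose $D$ with
$$\deg_x\phi\le D+2,\qquad\deg_xv\le D,\qquad\deg_xu\le D+1.$$
The relation implies $\deg_x\theta\le D$. By (5.1), relations with the same bounds hold at all later indices.

Consider the series $x^iS^j$ with $0\le i\le D+1$ and $0\le j\le2$, together with $\phi S'$ if $\phi\neq0$. They are linearly dependent at every large integer $n$. All maximal minors of their coefficient matrix therefore vanish, and they are dependent over $k$.

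Suppose that $1,S,S^2$ are independent over $k(x)$, which can happen only in case (b). Then $S$ satisfies a unique equation $S'=vS^2+2uS+\theta$ over $k(x)$. Uniqueness and (5.1) give a ladder.

Otherwise $vS^2+2uS+\theta=0$ for coprime $v,u,\theta\in k[x]$. Since $a^+S^+$ solves (2.5), Lemma 2.1(b) shows that $S\notin k(x)$. Hence $\theta\ne0$, and the triple is unique once $\theta$ is monic.

The map (5.1) preserves coprimality, so $(v_1,u_1,\theta_1)=c\,(v,u,\theta)^+$ with $c\in k^\times$. In particular $\deg_xv=\deg_x\theta$, and the relation gives $2u\sim-x\theta$ as $x\to\infty$. Then also $2u_1\sim-x\theta$, so $c=1$. Thus $J$ has Chebyshev type, and in particular it has a ladder. ∎

## 6. Every rational Darboux transform is bispectral

We use the factorisation method of [BHY] and the reflection introduced in [GY]. The additional point is that the required reflection symmetry is automatic.

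**Proposition 6.1.** *If $J$ is Darboux equivalent to a Bochner operator, then $J$ is bispectral. If $J$ does not have Chebyshev type, one operator $L\in\mathbb C(x)[\partial_x]$ works for every solution of its Lax pair.*

*Proof.* Let $\mathcal E=k[T,T^{-1}]$, a ring without zero divisors. Let $J_0$ be the Bochner operator. Composing the steps gives $F,F^\dagger\in\mathcal E$ and $0\neq f\in\mathbb C[x]$ with
$$JF=FJ_0,\qquad F^\dagger F=f(J_0).$$
Let $\psi$ be a nonzero solution of the Lax pair of $J_0$, and put $\mathcal D=\mathbb C(x)[\partial_x]$.

Make $\mathcal E$ a $k[x]$-module by letting $k$ act on the left and $x$ act by right multiplication by $J_0$. Then $D\mapsto D\psi$ is $k[x]$-linear, and it is injective by Lemma 5.1. The elements $1,T^{-1}$ form a basis. So do $1$ and
$$K=U+a\Theta T^{-1},\qquad\text{which satisfies}\quad K\psi=\sigma\psi'.$$
In this proof $a,b,U,\Theta$ refer to $J_0$.

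**Step 1: a criterion.** Suppose that there are nonconstant $g_1,g_2\in\mathbb C[n]$ and $L_1,L_2\in\mathcal D$ with
$$g_1F\psi=L_1\psi,\qquad F^\dagger g_2\psi=L_2\psi.\tag{6.1}$$
Put $\chi=L_2f^{-1}F\psi-g_2\psi$. Operators in $n$ commute with operators in $x$, so
$$F^\dagger\chi=L_2\psi-F^\dagger g_2\psi=0.$$
Since $\sigma\psi'=K\psi$, some nonzero polynomial in $x$ times $\chi$ equals $D\psi$ with $D\in\mathcal E$. Then $F^\dagger D=0$, so $\chi=0$. Consequently
$$L_1L_2f^{-1}(F\psi)=g_1g_2\,F\psi,\tag{6.2}$$
and $J$ is bispectral.

**Step 2: the cases with a linear eigenvalue.** If $g_1,g_2$ are sufficiently divisible, the coordinates of $g_1F$ and $F^\dagger g_2$ in the basis $1,K$ lie in $\mathbb C[n,x]$. For (H) and (L), equation (4.2) converts powers of $n$ into differential operators. This gives (6.1).

For Chebyshev type we may take $J_0=T+T^{-1}$, $x=z+z^{-1}$ and $\psi=z^n$. The same argument works with $\mathcal D=\mathbb C(z)[\partial_z]$, since $T\psi=z\psi$ and $n\psi=z\partial_z\psi$.

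**Step 3: the reflection.** It remains to treat (J) when $J$ does not have Chebyshev type. Define an involutive automorphism of $\mathcal E$ by
$$g^*(n)=g(-1-n),\qquad T^*=aT^{-1}.$$
From (4.1) one checks that $J_0^*=J_0$ and $K^*=K=(2n+1)T-U^+$. So $*$ acts coefficientwise in the basis $1,K$.

Call the difference between the highest and lowest powers of $T$ in $F$ its *width*. By Lemmas 2.2(a) and 4.1, a step along an eigenline at a root of $\sigma$ stays within family (J). Adding such a step if necessary, we may assume that the width is even.

If $F=F_1(J_0-c)$, then $f(c)=0$, and we replace $F,f$ by $F_1,f/(x-c)$. The width stays even. So we may also assume that $F$ has no such right factor.

We claim that the left ideal $I=\mathcal EF$ satisfies $I^*=I$. Grant this, and multiply $F$ on the left by a power of $T$ to centre its support. Then $F^*=cF$ for some $c\in k$. Replace $F$ by $(1+c)F$, or by $(2n+1)F$ if $c=-1$, and adjust $F^\dagger$ accordingly. These changes only shift and rescale the eigenfunctions.

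Now $F^*=F$, and $F^\dagger F=f(J_0)$ shows that $F^\dagger$ is invariant too. Choose $g_1,g_2\in\mathbb C[n(n+1)]$ sufficiently divisible. The coordinates of $g_1F$ and $F^\dagger g_2$ then lie in $\mathbb C[n(n+1),x]$, and (4.2) gives (6.1).

**Step 4: proof of the claim.** The ideal $I$ is a $k[x]$-submodule containing $f(x)\mathcal E$. So $\mathcal E/I$ is the direct sum of its components at the roots $x_0$ of $f$.

Consider a nonzero component. Since $I\not\subset t\mathcal E$, its reduction modulo $t$ is one-dimensional over $k$, and is spanned by the class of $1$. The component is therefore $k[t]/(t^N)$, generated by $1$.

In this component, let $K$ have class $w$. Then $T$ has class $\rho=(w+U^+)/(2n+1)$, and $\rho$ satisfies (2.5). By (4.1), this is equivalent to
$$U(w-w^-)+ww^-=n^2\sigma+2\nu x+\kappa\pmod{t^N}.\tag{6.3}$$
The pairs $(N,w)$ determine $I$, so it suffices to prove that $w^*=w$. Replacing $n$ by $-n$ shows that $w^*$ also solves (6.3). A subscript $0$ will denote the value at $t=0$.

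*Suppose that $\sigma(x_0)\ne0$.* The function $\rho_0$ is bounded, and its limit $\rho_\infty$ satisfies $(2\rho_\infty-x_0)^2=\sigma(x_0)$. Thus $\deg w_0=1$, so $w_0^*\ne w_0$. Hence $B(x_0)$ has two invariant lines.

Let $E_0$ act on them by $\pm1$, and solve $E'=[A,E]$ in $\mathfrak{sl}_2(k[[t]])$ with initial value $E_0$. This is possible because $A$ is regular at $x_0$. Uniqueness gives $E^+B=BE$. The coefficients of $E$ lie in one ring $\mathbb C[n,1/g]$, and their degrees grow at most linearly. Lemma 3.4 gives Chebyshev type, a contradiction.

*So $\sigma(x_0)=0$.* If $\delta=1$, we may take $x_0=1$ by symmetry. Put $\alpha^2=2\nu x_0+\kappa$.

Suppose that $w\ne w^*$, and let $D\in k^\times$ be the lowest nonzero coefficient of $w-w^*$. Then $D^*=-D$, so **$\deg D$ is odd**. Subtracting the two copies of (6.3) gives
$$\frac{D}{D^-}=\frac{U_0-w_0^*}{U_0+w_0^-}.\tag{6.4}$$
At $t=0$, equation (6.3) has the solutions $w_0=\pm\alpha$. If $\alpha\ne0$, any other solution gives
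$$\frac{g}{g^-}=\frac{U_0-\alpha}{U_0+\alpha},\qquad\text{where}\quad g=\frac{w_0-\alpha}{w_0+\alpha}.\tag{6.5}$$
If $\alpha=0$, any other solution satisfies $1/w_0-1/w_0^-=1/U_0$. There are three cases.

* **Either $\delta=0$ and $\alpha\ne0$, or $\delta=1$ and $\alpha\notin\mathbb Z$.** We show that the difference equation in (6.5) has no solution $g\in k^\times$. If $\delta=0$, its right side tends to $-1$, whereas $g/g^-\to1$.

  If $\delta=1$, put $\beta^2=\kappa-2\nu$. The right side has zeros $\frac12(\alpha\pm\beta)$ and poles $-\frac12(\alpha\pm\beta)$, and these must match modulo $\mathbb Z$. As $\alpha\notin\mathbb Z$, this forces $\alpha,\beta\in\frac12+\mathbb Z$. The residues of $A$ at $1$ and $-1$ have eigenvalues $\pm\alpha/2$ and $\pm\beta/2$. Lemmas 2.2 and 4.1 therefore lead by Darboux steps to $\alpha=\beta=\frac12$. This is the constant-coefficient operator, which is excluded.

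  Hence $w_0=\pm\alpha$. But then (6.4) says that $D$ or $1/D$ solves the same difference equation, a contradiction.

* **$\delta=1$ and $\alpha\in\mathbb Z$.** If $\alpha\ne0$, any $g$ in (6.5) has degree $-2\alpha\neq0$, so in all cases $w_0\to\pm\alpha$. If $\alpha=0$, then $w_0=0$, because the difference of a rational function cannot be asymptotic to $1/n$. Now (6.4) gives $\deg D=\mp2\alpha$, which is even.

* **$\delta=\alpha=0$.** Here $U_0=\nu/n$ with $\nu\neq0$. So $w_0=0$ or $w_0=2\nu/(n^2+n+c)$. Then (6.4) gives $\deg D=0$ or $-4$, which is even.

Each case is contradictory, so $w^*=w$. This proves the claim.

Finally, suppose that $J$ does not have Chebyshev type. Its ladder is unique, so the solutions of its Lax pair are the functions $F\psi$, up to one factor in $x$ with rational logarithmic derivative. The operators $L_1,L_2$ do not depend on $\psi$. Conjugating (6.2) by that factor proves the last assertion. ∎

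## 7. Proofs of the main theorems

**Proof of Theorem 1.** Lemma 5.2 gives (1)⇒(2). Lemma 5.3 and Theorem 4.2 give (2)⇒(4). Proposition 6.1 gives (4)⇒(1). Lemma 5.4(a),(b) and Theorem 4.2 give (3)⇔(4). ∎

**Proof of Theorem 2.** Suppose that the $P_n$ are eigenfunctions of a nonscalar differential operator. Its eigenspaces are finite-dimensional, so the eigenvalues are not eventually constant. Lemma 5.2 shows that $a,b$ are rational.

Conversely, let $a,b$ be rational. By Lemma 5.4(b), $J$ has a ladder. If $J$ had Chebyshev type, Lemma 5.4(a) and (3.3) would put $S_0$ in $\mathbb C(x,\sqrt\sigma)$. So it does not. By Lemma 5.4(c), each $S_n$ then satisfies only one Riccati equation over $\mathbb C(x)$.

Start from the linear equation $S_0'=2u_0S_0+\theta_0$, and put $a(0)=1$ and $\theta_{-1}=0$. Iterating (5.1) gives matrices $A_n$ satisfying (2.1) for all $n\ge0$. By uniqueness, they agree with the ladder for large $n$.

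The matrix $A_0$ is upper triangular. Choose $\gamma\ne0$ with $\gamma'=u_0\gamma$. Then $\gamma\,(P_n,P_{n-1})^{\mathsf T}$ solves $Y'=A_nY$ for $n=0$, and hence for all $n$. Proposition 6.1, followed by conjugation by $\gamma$, gives a nonscalar $L\in\mathbb C(x)[\partial_x]$ with $LP_n=\lambda(n)P_n$ for large $n$.

It remains to show that $L$ has polynomial coefficients. We use the duality argument of [CS]. Let $\mathbf u$ be the moment functional. A coefficient of the principal part of $Lp$ at a point $x_0$ is a linear functional $\eta$ of $p\in\mathbb C[x]$.

This functional kills $P_n$ for large $n$, so $\eta(p)=\mathbf u(qp)$ for some polynomial $q$. It also kills $(x-x_0)^N\mathbb C[x]$ for large $N$. Quasi-definiteness forces $q=0$. Thus $L$ preserves $\mathbb C[x]$. Applying it successively to $1,x,x^2,\dots$ shows that its coefficients are polynomials. ∎
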